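# Solvability with a loss of 1+ε derivatives under condition (Ψ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a pseudodifferential operator of principal type satisfying condition (ψ) is locally solvable with a loss of $1+\varepsilon$ derivatives, for every $\varepsilon>0$. The best previous bound was Lerner's $3/2$. The result is optimal: no fixed weight growing more slowly than every power of the frequency, such as a logarithm, can replace the $\varepsilon$ for all these operators.

**Contents**

1. Introduction and statement of the results
2. The geometry of condition (ψ)
3. Energy estimates for model operators
4. Proof of the semi-classical estimate
5. From semi-classical to local estimates

A. Appendix: optimality

## 1. Introduction and statement of the results

### 1.1. Introduction

Lewy's vector field [Lw] showed in 1957 that a linear equation with smooth coefficients may have no local solution. Nirenberg and Treves [NT] conjectured that, for operators of principal type, local solvability is equivalent to a sign condition on the principal symbol, called (ψ). Necessity is due to Moyer and Hörmander [H2, §26.4]. Sufficiency, with a loss of one derivative compared with the elliptic case, was proved by Beals and Fefferman [BF] for differential operators and by Lerner [L1] in two dimensions. Lerner then found three-dimensional operators for which a loss of one derivative is not enough [L2].

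Dencker proved the conjecture with a loss of 2 derivatives [D1], and then of $3/2+\varepsilon$ [D2]. Lerner [L3] reached $3/2$ and suggested that the true loss is $1+\varepsilon$. To my knowledge $3/2$ has remained the best bound (see [D3], [D4]). This paper proves that the loss is $1+\varepsilon$.

### 1.2. Statement of the results

Let $P$ be a properly supported polyhomogeneous pseudodifferential operator of order $m$ on a smooth manifold $\mathcal M$. We assume that its principal symbol $p$ is of principal type:
$$p(y,\eta)=0,\ \eta\ne0\ \Longrightarrow\ \partial_\eta p(y,\eta)\neq0.\tag{1.2.1}$$

**Definition 1.2.1.** The symbol $p$ satisfies condition (ψ) if, for every non-vanishing smooth homogeneous $a$, $\operatorname{Im}ap$ never passes from negative to positive values along an oriented null bicharacteristic of $\operatorname{Re}ap$.

Locally it suffices to test one $a$ with $H_{\operatorname{Re}ap}\ne0$ [H2, §26.4].

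**Theorem 1.2.2.** *Assume that $p$ satisfies condition (ψ). Let $s\in\mathbb R$, $\varepsilon>0$ and $y_0\in\mathcal M$. Then $y_0$ has a neighborhood $V$ such that, for every $f\in H^s_{\rm loc}$, some $u\in H^{s+m-1-\varepsilon}_{\rm loc}$ satisfies $Pu=f$ in $V$.*

**Theorem 1.2.3.** *Let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\omega(\lambda)=O(\lambda^\varepsilon)$ at infinity for every $\varepsilon>0$. There is a first-order operator $P$ on $\mathbb R^3$ satisfying (1.2.1) and (ψ) with the following property. For each neighborhood $V$ of $0$ there is $f\in L^2$ such that $Pu=f$ has no solution in $V$ with $u\in\omega(|D|)L^2$.*

In Theorem 1.2.2, $V$ depends on $s$ and $\varepsilon$. I do not know whether it can be chosen independently of $\varepsilon$.

**Remark 1.2.4.** The proof splits the phase space in two, according to the size of the iterated Poisson brackets of the symbol taken at different times. Where some bracket is large, we estimate $u$ by a maximum principle for holomorphic first integrals. Where all brackets are small, the Dencker–Lerner multiplier is much smaller than its general bound, and the energy inequality of [L3] gives the result.

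That inequality is used in both parts. Cells adapted to brackets come from the Egorov–Hörmander theory of subelliptic operators [H2, Ch. 27]. The maximum principle is related to Hörmander's propagation along two-dimensional bicharacteristics [H1] and to Sjöstrand's complex weights [S]. Lemma 2.2.2 is a known argument with chains of ideals (see [NY]). The operators of Theorem 1.2.3 have the form introduced in [L2].

### 1.3. Some notations

We write $X=(x,\xi)=(x_1,\xi_1,X')\in\mathbb R^{2n}$ and $H_ab=\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$. The Weyl quantization is $a^w$, with $D=-i\partial$, and $\operatorname{Op}(a)=a(x,h\xi)^w$. The class $S(A,\sigma)$ is defined by $|\partial^\alpha a|\le C_\alpha A\sigma^{-|\alpha|}$. We use the standard calculus, including Egorov's theorem, the sharp Gårding inequality and almost orthogonality ([H2, Ch. 18], [Z]).

Cutoffs take values in $[0,1]$, and $\phi\prec\tilde\phi$ means that $\tilde\phi=1$ near $\operatorname{supp}\phi$. We fix a cutoff $\chi$ equal to 1 for $|X|\le1$ and supported in $|X|<2$, and put $\chi_\rho=\chi(\cdot/\rho)$.

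Let $\Pi_Z$ be the rank-one projection with Weyl symbol $2^ne^{-|X-Z|^2}$. The Wick quantization is $a^{\rm Wick}=(2\pi)^{-n}\int a(Z)\Pi_Z\,dZ$.

For a real function $q(t,X)$, the condition corresponding to (ψ) for the adjoint is
$$q(t,X)>0,\ s>t\ \Longrightarrow\ q(s,X)\ge0.\tag{1.3.1}$$
For an interval $J$ we put $q_J=\int_Jq\,dt$. Condition (1.3.1) implies
$$\int_I|q(t,X)|\,dt\le2\sup_{J\subset I}|q_J(X)|.\tag{1.3.2}$$

### 1.4. The Dencker–Lerner multiplier

**Theorem 1.4.1** ([L3], Definitions 2.1.4 and 2.4.4, Theorems 2.4.5 and 3.4.1). *Let $q(t,X)$ be real and smooth, vanish for $|t|\ge1$, be bounded in $S(\Lambda,\Lambda^{1/2})$ and satisfy (1.3.1). There are $T_0,c,C>0$, depending on finitely many semi-norms of $q$, with the following property. For $T\le T_0$ there is a real function $\mu=\gamma\delta+\Theta$ such that $M=\mu^{\rm Wick}$ satisfies*
$$\dot M+2\operatorname{Re}(q^wM)\ge cT^{-1}\Lambda^{-1/2}(1+M^2),\qquad|t|\le T.\tag{1.4.1}$$
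*Moreover:*

(a) *$\delta=\min(\operatorname{dist}(X,\mathbb X_-(t)),\Lambda^{1/2})-\min(\operatorname{dist}(X,\mathbb X_+(t)),\Lambda^{1/2})$ is nondecreasing in $t\in\mathbb R$, where $\{\pm q(t,\cdot)>0\}\subset\mathbb X_\pm(t)\subset\{\pm q(t,\cdot)\ge0\}$;*

(b) *$1\le\gamma\le5$ and $|\nabla\gamma|\le C\Lambda^{-1/2}$;*

(c) *$|\Theta|\le2$, and for $s_-\le t\le s_+$,*
$$|\Theta(t,X)|\le\delta(s_+,X)-\delta(s_-,X)+C\sum_\pm\frac{\langle\delta(s_\pm,X)\rangle}{|\nabla q(s_\pm,X)|}.$$

In [L3] the right side of (1.4.1) contains $(\langle\delta\rangle^2)^{\rm Wick}$, which dominates a multiple of $1+M^2$ because $|\mu|\le7\langle\delta\rangle$. The denominator in (c) is there a weight $\nu^{1/2}\ge c|\nabla q|$. The Fourier transform is normalized differently, which only affects constants.

All derivatives of positive order of the Weyl symbol of $M$ are bounded. Hence, uniformly in $T$,
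$$\|M\|\le C\Lambda^{1/2},\qquad\|[M,a^w]\|\le C\Lambda^{-1/2}\quad\text{for }a\in S(1,\Lambda^{1/2}).\tag{1.4.2}$$

## 2. The geometry of condition (ψ)

### 2.1. The basic structure

Let $q,q_0$ be real, with all $t$-derivatives bounded in $S(\Lambda,\Lambda^{1/2})$ and $S(1,\Lambda^{1/2})$ respectively. Assume that $q$ satisfies (1.3.1), and put
$$L=\partial_t-q^w-iq_0^w.$$
The letter $\psi$ denotes a fixed compactly supported cutoff evaluated at $\Lambda^{-1/2}X$. Sections 2–4 prove the following estimate.

**Theorem 2.1.1.** *Let $0<\varepsilon<1/2$ and $\psi\prec\tilde\psi$. There are $T_0,C$ such that, for $T\le T_0$, for $\Lambda$ large depending on $T$, and for $u\in C_0^\infty((-T,T);\mathcal S(\mathbb R^n))$,*
$$\|\psi^wu\|\le\Lambda^\varepsilon\|\tilde\psi^wLu\|+CT^{1/2}\|u\|+O(\Lambda^{-\infty})\|Lu\|,$$
*the norms being those of $L^2(\mathbb R^{1+n})$.*

Write $f=Lu$ and assume $T\le1/4$. Without changing $f$, we multiply $q,q_0$ by a cutoff in $t$ equal to 1 on $[-T,T]$ and supported in $[-2T,2T]$. We then add $\Lambda\vartheta(t)$ to $q$, where $\vartheta$ is odd, supported in $1/2<|t|<1$, nonnegative for $t>0$, and $\int_0^1\vartheta=1$. Condition (1.3.1) still holds, and
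$$\int_{-1}^1\big(\sup_X|q''_{XX}|+\sup_X|q_0|\big)dt\le CT.\tag{2.1.1}$$

Put $K=\Lambda^{\varepsilon/4}$ and fix an integer $N\ge8/\varepsilon$. Parameters are chosen in the order $\varepsilon$, $N$, $k$ (Proposition 3.2.2), $T$, $\Lambda$. The letter $A$ denotes a large constant which may depend on $k$. A quantity is $o(1)$ if, for fixed $A$, it is as small as we wish when $T$ is small and then $\Lambda$ is large.

An operator is *negligible* if its norm is $O(\Lambda^{-\infty})$, and $\equiv$ is equality modulo such operators. A number is negligible if it is $O(\Lambda^{-\infty})(\|u\|+\|f\|)$. Note that $\sup_t\|u(t)\|\le C\Lambda(\|u\|+\|f\|)$. Only polynomially many of the balls and cells below meet the supports of the cutoffs $\psi$, so negligible errors can be summed.

A *scale* $\ell$ is a power of 2 between a fixed positive power of $\Lambda$ and $C\Lambda^{1/2}/K$. If $g^Y$ is the Taylor polynomial of degree $N$ at $Y$ of $g\in S(\Lambda,\Lambda^{1/2})$, then
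$$g-g^Y\in S(\Lambda^{-1},\ell)\quad\text{on }|X-Y|\le A\ell.\tag{2.1.2}$$
This lets us exchange $q$ and $q^Y$ in the inequalities below.

Put $|J|_Y=\int_J|\nabla q(s,Y)|\,ds$. By (2.1.1), $|J|_{Y'}=|J|_Y+o(\ell)$ when $|Y'-Y|\le A\ell$. For $|t|\le T$, let $I(t,Y,\ell)\subset[-1,1]$ be the largest interval whose two halves $I^\pm$, on either side of $t$, satisfy $|I^\pm|_Y\le\ell$. Because of $\vartheta$, each half satisfies either $|I^\pm|_Y=\ell$ or $\int_{I^\pm}|q(s,Y)|ds\ge\Lambda$.

Let $d$ be given by Lemma 2.2.2 below. Let $\mathcal F_I$ be the set of brackets $H_{q_{J_1}}\cdots H_{q_{J_j}}q_{J_0}$ with $0\le j<d$ and $J_i\subset I$, and put
$$S_I(X)=\sup_{g\in\mathcal F_I}|g(X)|.$$
This increases with $I$.

Suppose $|I|_Y\le20\ell$ and $|X-Y|\le A\ell$. Then brackets with $j\ge1$ are $O(\ell^2)$ at $X$. For $g\in\mathcal F_I$ and $\alpha\ne0$,
$$|\partial^\alpha g(X)|\le C_\alpha\ell^{2-|\alpha|},\qquad \tfrac12\int_I|q(s,Y)|ds-CA\ell^2\le S_I(X)\le\int_I|q(s,Y)|ds+CA\ell^2.\tag{2.1.3}$$

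### 2.2. Three elementary lemmas

**Lemma 2.2.1.** *If $\int_I|q(s,X)|ds\le S$, there is a unit vector $e$ such that*
$$\int_I\big|\nabla q(s,X)-|\nabla q(s,X)|e\big|\,ds\le C(TS)^{1/2}.$$

*Proof.* Let $e'$ be a unit vector, $v(s)=e'\cdot\nabla q(s,X)$ and $\sigma=(S/T)^{1/2}$. By (2.1.1),
$$q(s,X\pm\sigma e')=\pm\sigma v(s)+\epsilon_\pm(s),\qquad\int_I|\epsilon_\pm|\le CS.$$
Each of these two functions of $s$ is $\le0$ before some time $\theta_\pm$ and $\ge0$ after it. If $\theta_+\le\theta_-$, then $\sigma v\ge-|\epsilon_+|$ after $\theta_+$ and $\sigma v\ge-|\epsilon_-|$ before $\theta_-$. Hence $\int_Iv_-\le C(TS)^{1/2}$. In the other case the same bound holds for $v_+$.

Take for $e$ the direction of $\int_I\nabla q\,ds$ (any direction if this vanishes). Apply the above to $e$ and to a basis of $e^\perp$. ∎

**Lemma 2.2.2.** *There is $d=d(n,N)$ with the following property. Let $b,g$ be polynomials of degree $\le2N$, and let $\rho\ge1$. Let $X(\sigma)$, $\sigma\in\mathbb C$, $|\sigma|\le\rho+1$, be a trajectory of $H_b$ on which $|\partial^\alpha b|\le2\ell^{2-|\alpha|}$ for $\alpha\ne0$. Then*
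$$\sup_{|\sigma|\le\rho}|g(X(\sigma))|,\qquad\sum_{j<d}|H_b^jg(X(0))|,\qquad\int_{-1}^1|g(X(\sigma))|\,d\sigma$$
*are equivalent, with constants depending only on $n,N,\rho$.*

*Proof.* View $H_b^jg$ as a polynomial in $X$ and in the coefficients of $b$ and $g$. By Hilbert's basis theorem, $H_b^dg=\sum_{j<d}c_jH_b^jg$ for some $d$ and some polynomials $c_j$.

At a point of the trajectory, translate that point to 0, dilate so that $\ell=1$, drop the constant term of $b$ and normalize the coefficients of $g$. This gives $|H_b^dg|\le C\sum_{j<d}|H_b^jg|$ at that point. Gronwall's lemma shows that the first two quantities are equivalent. The functions $g(X(\sigma))$ for which they are of size one form a normal family with no zero limit, and this handles the third. ∎

**Lemma 2.2.3.** *Suppose all derivatives of $g(s)$ on $[-1,1]$ are $O(\Lambda^C)$, with $C$ fixed. For $\beta>0$, large $\Lambda$ and every interval $J$,*
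$$\sup_J|g|\le1+\Lambda^\beta|J|^{-1}\int_J|g|.$$

*Proof.* On subintervals of length $\Lambda^{-\beta/2}|J|$, $g$ differs by $O(\Lambda^{-1})$ from a polynomial of fixed degree. Use the equivalence of norms on such polynomials. ∎

### 2.3. Normal forms

In this subsection $I=I(t,Y,\ell)$ and
$$\int_I|q(s,Y)|\,ds\le A\ell^2.\tag{2.3.1}$$
Thus $|I^\pm|_Y=\ell$. Put $b=\frac12q_I^Y$ and $a(s)=|\nabla q(s,Y)|/\ell$.

**Lemma 2.3.1.** *There is a canonical transformation $\kappa_0$ of $\mathbb R^{2n}$, quantized by a unitary operator $U_0$, with the following properties. It is holomorphic over the complex ball of center $Y$ and radius any prescribed multiple of $\ell$. There*
$$b\circ\kappa_0=\ell\xi_1,\qquad\kappa_0'=O+o(1),\qquad\kappa_0''=o(1)/\ell,$$
*where $O$ is a constant orthogonal matrix.*

*Proof.* Lemma 2.2.1 gives $|\nabla b(Y)|=\ell(1+o(1))$. After an affine symplectic map with linear part $O+o(1)$ and a dilation by $\ell$, we have $\ell^{-2}b=\xi_1+b_2$. Here $b_2=O(T^{1/2})$ on the complex ball of radius $T^{-1/10}$.

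Following Moser's method, solve $H_{\xi_1+\theta b_2}g_\theta=b_2$ for $0\le\theta\le1$, with $g_\theta=0$ on $x_1=0$. The solution is real, holomorphic and $O(T^{2/5})$ on a ball of comparable radius. The function $\xi_1+\theta b_2$ is constant along the flow of $H_{g_\theta}$. Cut off $g_\theta$ on the real domain and take its flow and its unitary propagator, with semi-classical parameter $\ell^{-2}$. ∎

By Egorov's theorem, $U_0^*g^wU_0$ is pseudodifferential for $g\in S(\Lambda,\ell)$. Where $\nabla g\in S(\ell,\ell)$, its Weyl symbol is $g\circ\kappa_0$ modulo $S(\ell^{-2},\ell)$.

For a real point $X_0=\kappa_0(Z_0)$ and $S\ge1$, the *coordinates of size $S$ at $X_0$* are
$$\kappa(X)=\kappa_0\big(Z_0+(\ell x_1,\ S\xi_1/\ell,\ S^{1/2}X')\big).$$
They multiply the symplectic form by $S$. In them $b=b(X_0)+S\xi_1$ and $H_b=\partial_{x_1}$.

Call an interval $I'$ *admissible* if $I'\supset I$ and $|I'|_Y\le20\ell$, and put
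$$\sigma_{I'}(X_0)=\int_{I'}\sup_{x_1\in\mathbb C,\,|x_1|\le1}|q^Y(s,\kappa(x_1,0,0))|\,ds.$$

**Lemma 2.3.2.** *Let $I'$ be admissible and $|X_0-Y|\le A\ell$.*

(i) *If $\max(1,\sigma_{I'}(X_0))\le S\le A\ell^2$, then in the coordinates of size $S$ at $X_0$*
$$S^{-1}q^Y\circ\kappa=a(s)\xi_1+r(s,x_1)+e(s,X),\qquad\int_{I'}\sup_{X\in\mathbb C^{2n},\,|X|\le A}|e|\,ds=o(1).$$
*Here $r$ is the restriction of the left side to $\xi_1=0$, $X'=0$. For $\rho\le A$ it satisfies $\sup_{|x_1|\le\rho}|r|\le C_\rho\sup_{|x_1|\le1}|r|$.*

(ii) *$C^{-1}(\sigma_{I'}(X_0)+1)\le S_{I'}(X_0)+1\le C(\sigma_{I'}(X_0)+1)$.*

(iii) *If $1\le R\le A\ell^2$ and $g\in\mathcal F_{I'}$, then in the coordinates of size $R$ at $X_0$, every derivative of $g\circ\kappa$ at $0$ is $O(S_{I'}(X_0)+R)$.*

*The constants $C_\rho$ and $C$ depend only on $n,N$ (and $\rho$).*

*Proof.* (i) The bound for $r$ is Lemma 2.2.2. At the points $\kappa(x_1,0,0)$ with $-1\le x_1\le1$, Lemma 2.2.1 gives
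$$\int_{I'}|\nabla q^Y\wedge\nabla b|\,ds\le C\ell(TS)^{1/2}.$$
Apply Lemma 2.2.2 to the components of $\nabla q^Y\wedge\nabla b$. The same bound follows, with a constant depending on $A$, for the integral of the supremum over complex $|x_1|\le A$.

Since $b\circ\kappa_0=\ell\xi_1$, the $X'$-gradient of $q^Y\circ\kappa_0$ on this disc is therefore $o(S^{1/2})$ in $L^1(I')$. Lemma 2.2.1 and (2.1.1) also give $\nabla q^Y=a(s)\nabla b+o(\ell)$ in $L^1(I')$. Hence $\partial_{\xi_1}(q^Y\circ\kappa_0)=\ell a(s)+o(\ell)$. Finally, the Hessian of $q^Y\circ\kappa_0$ is $o(1)$ in $L^1(I')$. Taylor's formula in $(\xi_1,X')$ gives (i), since $S/\ell\le(AS)^{1/2}$.

(ii) Use Lemma 2.2.2, then (1.3.2), then Lemma 2.2.2 again:
$$\sigma_{I'}(X_0)\le C\int_{-1}^1\!\int_{I'}|q^Y(s,\kappa(x_1,0,0))|\,ds\,dx_1\le C\sup_{J\subset I'}\sum_{j<d}|H_b^jq_J^Y(X_0)|+1.$$
This is the first inequality. If $\sigma_{I'}(X_0)\ge\ell^2$, the second follows from the bound $O(\ell^2)$ on brackets. Otherwise apply (i) with $S=\sigma_{I'}(X_0)+1$. Each $q_J^Y\circ\kappa$ is $O(S)$ on a fixed complex ball, and each Poisson bracket acquires a factor $S^{-1}$ in these coordinates. By Cauchy's inequalities all brackets are $O(S)$, together with their derivatives.

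(iii) If $\sigma_{I'}(X_0)\le A\ell^2$, repeat this argument with $S=\sigma_{I'}(X_0)+R$ and use $R\le S$. Otherwise use (2.1.3). ∎

## 3. Energy estimates for model operators

### 3.1. Preliminaries

In this section $h$ is a small parameter and $\|\cdot\|$ is the norm of $L^2(\mathbb R^n)$. Time intervals are contained in $[-1,1]$.

**Lemma 3.1.1.** *There are $k_0$ and $\epsilon_0>0$, depending only on $n$, with the following property. Let $p,p_1$ be smooth real symbols with compact support, whose $X$-derivatives of order $\le k_0$ are bounded by $\epsilon_0$. Let $p$ satisfy (1.3.1), and let $B(t)$ be operators of norm $O(h^{3/4})$. If*
$$\partial_tv-\operatorname{Op}(h^{-1}p+ip_1)v-Bv=f\quad\text{on }[t_1,t_2],$$
*then for small $h$*
$$\sup\|v\|\le Ch^{-2}\Big(\|v(t_1)\|+\|v(t_2)\|+\int\|f\|dt\Big).$$

*Proof.* A dilation puts $h^{-1}p$ in $S(\Lambda,\Lambda^{1/2})$ with $\Lambda=1/h$. Change the time variable so that the interval becomes $[-T_0,T_0]$, by a map which is flat at the end points, and extend the symbols by zero. For small $\epsilon_0$, Theorem 1.4.1 applies.

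Differentiate $\langle Mv,v\rangle$. The right side of (1.4.1) absorbs the term containing $p_1$, by (1.4.2). It absorbs the term containing $B$ since $h^{3/4}\ll h^{1/2}$. Hence
$$\int\|v\|^2\le Ch^{-1}\Big(\|v(t_1)\|^2+\|v(t_2)\|^2+\sup\|v\|\int\|f\|\Big).$$
Conclude with $\sup\|v\|^2\le\|v(t_1)\|^2+Ch^{-1}\int\|v\|^2+2\sup\|v\|\int\|f\|$. ∎

We shall conjugate by weights of polynomial size. Let $\mathcal L=\partial_t-\operatorname{Op}(h^{-1}p+p_0)$. Suppose $p,p_0$, a complex function $g$ and $\partial_tg$ have bounded $X$-derivatives of all orders. Put
$$\lambda=j\log(1/h),\qquad W=\operatorname{Op}(e^{\lambda g}),$$
with $j$ fixed. Each derivative of $e^{\lambda g}$ costs only a factor $\lambda$. The calculus therefore shows that $W$ is invertible for small $h$ and that
$$W\mathcal LW^{-1}=\mathcal L-\lambda\operatorname{Op}(\partial_tg+iH_pg)+O(h^{3/4}).\tag{3.1.1}$$
For a given $j$, only finitely many derivatives are used.

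**Lemma 3.1.2.** *Let $\Omega$ be a ball, $\phi\in C_0^\infty(\Omega)$, and $\tilde\phi=1$ near $\bar\Omega$. Let $p$ be real, and let $p,p_0$ have derivatives which are bounded near $\bar\Omega$ and $O(h^{-C})$ elsewhere. If $p\ge0$ on $[t_1,t_2]\times\Omega$ and $\int_{t_1}^{t_2}p\,dt\ge c>0$ on $\Omega$, then*
$$\|\operatorname{Op}(\phi)v(t_1)\|\le C\int\|\operatorname{Op}(\tilde\phi)\mathcal Lv\|dt+O(h^\infty)\Big(\sup\|v\|+\int\|\mathcal Lv\|dt\Big).$$
*If instead $-p$ satisfies these conditions, the estimate holds for $v(t_2)$.*

*Proof.* Take cutoffs $\phi\prec\phi_1\prec\phi_2$ supported in $\Omega$. Multiply $p,p_0$ by $\phi_2$, and put
$$g=-\int_{t_1}^t\phi_2p\,ds-c(1-\phi_1).$$
Then $g\le0$, and $g=0$ near $\operatorname{supp}\phi$ at time $t_1$. Also $g\le-c$ at time $t_2$, and at all times outside $\operatorname{supp}\phi_1$. So the modification of $\mathcal L$ changes $W\mathcal Lv$ by $O(h^{cj-C})\sup\|v\|$.

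By (3.1.1), the generator of the conjugated equation has real part $(h^{-1}-\lambda)\operatorname{Op}(\phi_2p)+O(1)$. This is bounded below by the sharp Gårding inequality. Integrate backward from $t_2$ and recall that $j$ is arbitrary. The second case follows by reversing time. ∎

### 3.2. The model operators

Fix constants $\rho_0\ge1$ and $c_0,C_0>0$, and let $C_\rho$ be as in Lemma 2.3.2.

**Definition 3.2.1.** A *model of order $k$* is an operator $\mathcal L=\partial_t-\operatorname{Op}(h^{-1}p+p_0)$ on $-1\le t\le1$, with $h\le1/k$ and smooth compactly supported symbols, such that the following hold for $|\alpha|\le k$.

1. $p$ is real and satisfies (1.3.1). Also $|\partial_X^\alpha p|\le h^{-1}$, $|\partial_X^\alpha p_0|\le1/k$ and $|\partial_X^\alpha\operatorname{Re}p_0|\le h^{3/4}$.

2. For real $|X|\le k$, $|\partial_X^\alpha(p-p^\flat)|\le h^2$. Here $p^\flat$ is holomorphic in the complex ball of radius $k$, where
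$$|p^\flat-a(t)\xi_1-r(t,x_1)|\le1/k.$$
Moreover $0\le a\le C_0$, and $r$ is holomorphic in $x_1$, with $|r|\le C_0C_\rho$ for $|x_1|\le\rho\le k$.

3. One of the following holds.
   - (a) $\int a\,dt\ge1$ on each of $[-1,0]$ and $[0,1]$; $r_J=0$ for some interval $J$ with $a_J\ge1$; and $\iint_{[-1,1]^2}|r|\,dx_1dt\ge c_0$.
   - (b) $r$ is independent of $x_1$; $\int(a+|r|)dt\ge1$ on each of $[-1,0]$ and $[0,1]$; $\int_{-1}^1a\le2$; and $\int_{-1}^1|r|\ge10\rho_0$.

**Proposition 3.2.2.** *There is an integer $k\ge\rho_0$ such that every model of order $k$ satisfies*
$$\|\operatorname{Op}(\chi_{\rho_0})v(0)\|\le h^{-k}\int\|\operatorname{Op}(\chi_k)\mathcal Lv\|dt+h^5\Big(\sup\|v\|+\int\|\mathcal Lv\|dt\Big).$$

### 3.3. Proof of Proposition 3.2.2

Suppose the proposition fails. Then there are models $\mathcal L_\nu$ of order $\nu\to\infty$ and functions $v_\nu$ with $\sup\|v_\nu\|+\int\|\mathcal L_\nu v_\nu\|=1$, such that
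$$\|\operatorname{Op}(\chi_{\rho_0})v_\nu(0)\|\ge h_\nu^5,\qquad\int\|\operatorname{Op}(\phi)\mathcal L_\nu v_\nu\|dt=O(h_\nu^\infty)\quad\text{for all }\phi\in C_0^\infty.$$
Pass to a subsequence along which the same alternative (a) or (b) holds and $a_\nu,r_\nu$ converge weakly in $t$, locally uniformly in $x_1$. Write the limit symbol as
$$\bar p=a(t)\xi_1+r(t,x_1),$$
with $r$ entire in $x_1$.

By (1.3.2), the lower bounds on $\int|r_\nu|$ persist in the limit up to a factor 2. In particular $r\ne0$. In case (a), $r$ is not of the form $a(t)V(x_1)$, since $r_J=0$ would force $V=0$.

Let $F_t$ be the wave front set of the sequence $v_\nu(t)$. Thus $X\notin F_t$ means that $\operatorname{Op}(\phi)v_\nu(t)=O(h_\nu^\infty)$ for some cutoff $\phi$ equal to 1 near $X$. The set $F_0$ meets $\operatorname{supp}\chi_{\rho_0}$, and we shall contradict this.

At a common Lebesgue point $\tau$ of $a$ and $r$,
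$$F_\tau\subset\{\bar p(\tau,\cdot)=0\}.\tag{3.3.1}$$
Indeed, suppose $\bar p(\tau,X)>0$. Then for large $\nu$ the integrals of $p_\nu$ over two short intervals, just before and just after $\tau$, are $\ge c>0$ near $X$. By (1.3.1), $p_\nu\ge0$ near $X$ after time $\tau$, and Lemma 3.1.2 applies. The negative case is symmetric.

Put
$$s(t)=\int_0^ta,\qquad z=x_1-is(t),\qquad\zeta=\xi_1+i\int_0^t(\partial_{x_1}r)(\tau,z+is(\tau))\,d\tau.$$
The functions $z,\zeta,X'$ are annihilated by $\partial_t+iH_{\bar p}$. A *first integral* is an entire function of them.

**Lemma 3.3.1 (maximum principle).** *Let $G$ be a first integral, $\Omega$ a bounded open box, $t_1\le t_*\le t_2$ and $X_*\in F_{t_*}\cap\Omega$. Then $|G(t_*,X_*)|\le\max_{\mathcal K}|G|$, where*
$$\mathcal K=\big([t_1,t_2]\times\partial\Omega\big)\cup\bigcup_{i=1,2}\{t_i\}\times(F_{t_i}\cap\bar\Omega).$$

*Proof.* Otherwise, after an affine change of $G$, we have $\operatorname{Re}G(t_*,X_*)=2c>0$ and $\operatorname{Re}G\le-2c$ on $\mathcal K$.

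Solve $\partial_tG_\nu+iH_{p^\flat_\nu}G_\nu=0$ with $G_\nu(0,\cdot)=G(0,\cdot)$, using the complex flow of $iH_{p^\flat_\nu}$. The limit flow is complete. By condition 2 and Gronwall's lemma, $G_\nu$ is thus holomorphic on any given bounded set for large $\nu$, and converges there uniformly to $G$.

Take a cutoff $\phi$ equal to 1 near $\bar\Omega$ and put $g=\phi G_\nu-c(1-\phi)$. If $\operatorname{supp}\phi$ is close enough to $\bar\Omega$, then $\operatorname{Re}g\le-c$ outside $\Omega$, and also near $F_{t_i}$ at time $t_i$. Near $\bar\Omega$, $\partial_tg+iH_{p_\nu}g=O(h^2)$.

Multiply the symbols of $\mathcal L_\nu$ by $\chi(x_1/L_1,\xi_1/L_2,X'/L_3)$, where $L_3^2=L_1L_2$. In the variables appearing in this cutoff, the parameter is $h/L_3^2$ and the principal symbol is
$$\chi\cdot\big(a_\nu\xi_1/L_1+r_\nu(t,L_1x_1)/L_3^2\big),$$
up to a term tending to 0 with all derivatives. Choose $L_1$ large, and then $L_2$ large. The cutoff then equals 1 near $\operatorname{supp}\phi$, and Lemma 3.1.1 applies to the modified operator for large $\nu$.

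Let $W=\operatorname{Op}(e^{\lambda g})$ with $\lambda=j\log(1/h)$. By (3.1.1), $Wv_\nu$ satisfies the equation of Lemma 3.1.1 with $\int\|f\|=O(h^{cj-3})$. Its values at $t_1$ and $t_2$ are $O(h^{cj})$. Hence $Wv_\nu(t_*)=O(1)$ for large $j$. Since $\operatorname{Re}g\ge c$ near $(t_*,X_*)$, $v_\nu(t_*)$ is $O(h^{cj})$ in a fixed neighborhood of $X_*$. As $j$ is arbitrary, $X_*\notin F_{t_*}$, a contradiction. ∎

**Lemma 3.3.2.** *Let a first integral $Z$ vanish on $F_{t_1}$. Suppose $t$ lies between $t_1$ and $t_2$, and that either $s(t_2)\ne s(t)$ or $F_{t_2}=\emptyset$. Then $Z$ vanishes on $F_t$.*

*Proof.* By symmetry, assume $t_1\le t\le t_2$. Let $X_*\in F_t$, and let $z_*$ be the value of $z$ at $(t,X_*)$. Put
$$\Psi=-(z-z_*)^2-(X'-X'_*)^2-i\beta(z-z_*)-\theta\zeta^2.$$
First take $\theta=0$. If $s(t_2)>s(t)$, choose $\beta>0$ so large that $\operatorname{Re}\Psi\le-2$ at time $t_2$. Otherwise take $\beta=0$. Then choose the sides of the box $\Omega$ in the variables $x_1,X'$ so far out that $\operatorname{Re}\Psi\le-2$ on them.

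For $x_1$ in this range, $\zeta-\xi_1$ is bounded. Choose $\theta>0$ small, and then the sides in $\xi_1$ far out. We obtain $\operatorname{Re}\Psi\le\operatorname{Re}\Psi(t,X_*)-1$ on $[t_1,t_2]\times\partial\Omega$ and on $\{t_2\}\times(F_{t_2}\cap\bar\Omega)$. Apply Lemma 3.3.1 to $Ze^{j\Psi}$ and let $j\to\infty$. This gives $Z(t,X_*)=0$. ∎

*End of the proof.* Suppose first that $a$ vanishes almost everywhere on one side of 0. We are then in case (b), and (3.3.1) gives a time $t_1$ on that side with $F_{t_1}=\emptyset$. On the other side, either $s$ is not constant or, for the same reason, some $F_{t_2}$ is empty. Lemma 3.3.2 with $Z=1$ gives $F_0=\emptyset$.

Suppose now that $s(-1)<0<s(1)$, and let $I^\circ=\{t:s(-1)<s(t)<s(1)\}$. For a Lebesgue point $\tau$, let $Z_\tau$ be the first integral equal to $\bar p(\tau,\cdot)$ at time $\tau$. By (3.3.1) and Lemma 3.3.2, $Z_\tau$ vanishes on $F_t$ for every $t\in I^\circ$. Since $Z_\tau-a(\tau)\zeta$ depends only on $z$, so does
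$$D=a(\tau')Z_\tau-a(\tau)Z_{\tau'}.$$

If some such $D$ is not zero, its zeros are countable. We can then choose $t_1\in I^\circ$ such that $D$ has no zero on the line $\operatorname{Im}z=-s(t_1)$. Hence $F_{t_1}=\emptyset$, and $F_0=\emptyset$ by Lemma 3.3.2.

If every $D$ is zero, then $Z_\tau=a(\tau)Z$ for a single first integral $Z$, which vanishes on $F_0$. Thus $\bar p(t,\cdot)=a(t)Z(t,\cdot)$ for almost all $t$, and
$$\partial_tZ=-ia\{Z,Z\}=0.$$
So $Z=\xi_1+V(x_1)$ and $r=aV$, which is excluded in case (a). In case (b), $V$ is constant and $|V|=\int|r|/\int a\ge5\rho_0/2$. Then $F_0\subset\{\xi_1=-V\}$ misses $\operatorname{supp}\chi_{\rho_0}$.

Every case gives a contradiction. ∎

## 4. Proof of the semi-classical estimate

### 4.1. Spectral cutoffs

Let $R$ be a constant multiple of $\Lambda^{\varepsilon/(4k+20)}$. Take a real $\alpha\in C_0^\infty(\mathbb R^n)$ with $\sum_{j\in\mathbb Z^n}\alpha(\cdot-j)^2=1$. For $Y=(y,\eta)\in\ell\mathbb Z^{2n}$ put
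$$\Phi_Y=\alpha((x-y)/\ell)\,\alpha((D-\eta)/\ell).$$
Then $\sum\Phi_Y^*\Phi_Y=1$. Each $\Phi_Y$ has a symbol in $S(1,\ell)$ and is microlocally supported in $|X-Y|\le C\ell$.

Let $I=I(t,Y,\ell)$. The Taylor polynomials $g^Y$, $g\in\mathcal F_I$, form a compact set in a space of dimension $D_0=D_0(n,N)$. Choose among them a basis $g_i^Y$ of their span with maximal determinant. Every other element then has coordinates of modulus at most 1. By (2.1.2),
$$S_I\le\sum|g_i|+1\quad\text{on }|X-Y|\le A\ell.$$
Define
$$\mathcal N_Y=\sum(g_i^w)^2,\qquad E_Y=\mathbf 1_{[0,R^2]}(\mathcal N_Y),\qquad E_\ell^R(t)=\sum_Y\Phi_Y^*E_Y\Phi_Y.$$
We say that $E_Y$ is *attached to $I$*, with *threshold* $R$. Note that $0\le E_\ell^R(t)\le1$.

We use two kinds of charts at $(t,Y,\ell)$.

- A *plain chart* is $\kappa(X)=Y+\ell OX$, with $O$ orthogonal and symplectic, and $h=\ell^{-2}$.
- A *curved chart* is available under (2.3.1) when $R\le A\ell^2$. It consists of coordinates of size $R$, with $h=1/R$.

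In either case a unitary operator $U$ transforms operators with symbols in $S(\Lambda,\ell)$ into $h$-pseudodifferential operators. In particular $\Phi_{Y'}$, $\psi^w$, $q^w$ and $q_0^w$ do not enlarge microlocal supports in the chart. Put $C_1=2\sqrt{D_0}$.

**Lemma 4.1.1.** *Let $\phi$ be a cutoff in a chart, supported in a ball of fixed radius within distance $A\ell$ of $Y$. Let $E$ be a projection as above, built at a scale comparable to $\ell$ and at a point within $A\ell$ of $Y$, with threshold $R'$ comparable to $R$. Let $I'\supset I$ satisfy $|I'|_Y\le20\ell$. In a plain chart, assume also that $S_{I'}+R\ge c\ell^2$ near $\operatorname{supp}\phi$.*

(a) *If $E$ is attached to a subinterval of $I'$ and $S_{I'}\le R'/C_1$ near $\operatorname{supp}\phi$, then $\operatorname{Op}(\phi)U^*(1-E)\equiv0$.*

(b) *If $E$ is attached to $I'$ and $S_{I'}\ge C_1R'$ near $\operatorname{supp}\phi$, then $\operatorname{Op}(\phi)U^*E\equiv0$.*

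*Proof.* We may assume that $\phi$ is supported in a small ball. Let $S$ be the value of $S_{I'}+R$ at its center, and let $\mathcal N$ be the operator defining $E$. By Lemma 2.3.2(iii), or (2.1.3) in a plain chart, $S^{-2}U^*\mathcal NU$ has a bounded symbol near this ball. Its principal part $S^{-2}\sum g_i^2\circ\kappa$ is $\le(R'/S)^2-c$ in case (a), and $\ge(R'/S)^2+c$ in case (b).

Let $\mathcal N'$ be a self-adjoint pseudodifferential operator with the same symbol near the ball and the same inequality everywhere. Let $F=1-E$ in case (a) and $F=E$ in case (b). Then $Z=\operatorname{Op}(\phi)U^*F$ satisfies
$$\mathcal N'Z-ZS^{-2}\mathcal N\equiv[\mathcal N',\operatorname{Op}(\phi)]U^*F.$$
The spectra of $\mathcal N'$ and of $S^{-2}\mathcal N$ on the range of $F$ lie in half-lines at distance $\ge c/2$. Solving this equation by an integral of the two semigroups gives
$$\|Z\|\le Ch\|\operatorname{Op}(\tilde\phi)U^*F\|+O(h^\infty)\qquad\text{for }\phi\prec\tilde\phi.$$
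Iterate with nested cutoffs. ∎

### 4.2. The cells

Fix $\rho_0\ge C_1+2$ so that $\Phi_Y$ is microlocally supported in $|X|<\rho_0$ in a plain chart. Let $\ell_0=\ell_0(R)$ be the largest power of 2 with $C_2k\ell_0^2\le R$, where $C_2$ is a large constant depending on $n,N$. Fix $|t|\le T$.

**Base cells.** Let $\ell=\ell_0$ and $I=I(t,Y,\ell)$. If $\int_I|q(s,Y)|ds\le R/2C_1$, then $(1-E_Y)\Phi_Y\equiv0$ by (2.1.3) and Lemma 4.1.1(a). Otherwise call $Y$ a *base cell*.

For a base cell, shorten each half of $I$, if necessary, until the integral of $|q(s,Y)|$ over it equals $10\rho_0\ell^2$. At least one half reaches this value. Call the resulting interval $I_c$. By Lemma 2.2.1 and (2.1.1), in a suitable plain chart we have
$$\ell^{-2}q^Y\circ\kappa=a(s)\xi_1+\ell^{-2}q(s,Y)+e,$$
with $e$ as in Lemma 2.3.2(i). Alternative (b) of Definition 3.2.1 holds on $I_c$. Moreover, by (2.1.3) and the choice of $C_2$,
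$$S_I\ge R/8C_1\quad\text{for }|X|\le41k.\tag{4.2.1}$$

**Cells in curved charts.** Let $\ell\ge\ell_0$, $I=I(t,Y,\ell)$ and $I'=I(t,Y,3\ell)$. Choose $A$ in (2.3.1) so large that, when (2.3.1) fails, $S_I\ge C_1R+\ell^2$ near the support of $\Phi_Y$. In that case $E_Y\Phi_Y\equiv0$.

When (2.3.1) holds, take a curved chart in which $b=R\xi_1$. Take a lattice partition of unity $(\phi_c)$ of small fixed mesh, with centers $X_c$, and keep the cells near the support of $\Phi_Y$. By Lemma 2.3.2(iii), $S_I$ and $S_{I'}$ vary on a cell by only a small fraction of $S_I+R$ and $S_{I'}+R$. A cell is

- *outer* if $S_I(X_c)\ge2C_1R$;
- *inner* if $S_{I'}(X_c)\le R/2C_1$;
- *critical* otherwise.

For $Y'$ near $Y$ we have $I(t,Y',2\ell)\subset I'$. Lemma 4.1.1 thus gives
$$\begin{aligned}&E_YU\operatorname{Op}(\phi_c)\equiv0&&\text{(outer cells)},\\&(1-E_Y)U\operatorname{Op}(\phi_c)\equiv0,\quad(1-E_{2\ell}^R(t))\Phi_Y^*U\operatorname{Op}(\phi_c)\equiv0&&\text{(inner cells)}.\end{aligned}\tag{4.2.2}$$

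Consider a critical cell. Its center satisfies $|\xi_1|\le C_1+1$, since $2b$ is the Taylor polynomial of $q_I\in\mathcal F_I$. Let $X_c^0$ be obtained from $X_c$ by setting $\xi_1=0$, and center the chart there. Passing from $X_c$ to $X_c^0$ changes $\sigma_I$ and $\sigma_{I'}$ by at most $CR|\xi_1|$. By Lemma 2.3.2(ii), $\sigma_I(X_c^0)\le CR$. By the same lemma, for some $c_1=c_1(n,N)>0$, one of two cases occurs.

*First kind: $\sigma_{I'}(X_c^0)<c_1R$ and $|\xi_1|\ge4c_1$ at $X_c$.* By Lemma 2.3.2(i), both $q_{I^-}$ and $q_{I^+}$ have the sign of $\xi_1$ near the cell, with modulus $\ge c_1R$. If this sign is positive, then $q\ge0$ there throughout $I^+$, by (1.3.1). If it is negative, then $q\le0$ throughout $I^-$. After a change of time variable, Lemma 3.1.2 bounds $\|\operatorname{Op}(\phi_c)U^*\Phi_Y\psi^wu(t)\|$ by
$$C\int\|\operatorname{Op}(\chi_k)U^*f\|ds+\text{negligible}.\tag{4.2.3}$$

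*Second kind: $\sigma_{I'}(X_c^0)\ge c_1R$.* By continuity there is an interval $I_c$, with $I\subset I_c\subset I'$, such that $c_1R\le\sigma_{I_c}(X_c^0)\le CR$. Apply Lemma 2.3.2(i) on $I_c$, dividing by $R$ rather than by $CR$. Since $b(X_c^0)=0$, we have $r_I=0$. Alternative (a) of Definition 3.2.1 holds, with $c_0=c_0(n,N)$ by Lemma 2.2.2.

On $|X|\le41k$ we have $S_{I_c}\ge R|\xi_1|-1$. By Lemmas 2.3.2(i) and 2.2.2, we also have $\sigma_{I_c}\ge R(c(k)-20|\xi_1|-o(1))$ there, with $c(k)>0$. Combining these with Lemma 2.3.2(ii),
$$S_{I_c}\ge c'(k)R\quad\text{for }|X|\le41k.\tag{4.2.4}$$

**The estimate on a cell.** Let $c$ be a base cell or a critical cell of the second kind. Put $\Gamma_c^\rho=\operatorname{Op}(\chi_\rho)U^*$, and multiply the symbols of $U^*LU$ by $\chi_{20k}$. The Egorov remainder is $O(h)$ in $L^1(I_c)$, and $q_0$ is $O(T)$ in $L^1(I_c)$.

Take as a new time variable the primitive of a smooth positive majorant of the relevant semi-norms, with mass 1 on each half of $I_c$. We obtain a model of order $k$, with $C_0=C_0(n,N)$, provided $T$ is small and $\Lambda$ is large. The constants $\rho_0,c_0,C_0,C_\rho$ depend only on $n,N$, so this fixes $k$ without circularity.

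Apply Proposition 3.2.2 to $v=\Gamma_c^{3k}u$. The commutator with $\operatorname{Op}(\chi_{3k})$ is bounded and is supported away from $\operatorname{supp}\chi_k$. Up to a negligible term,
$$\|\Gamma_c^{\rho_0}u(t)\|\le CR^k\int\|\Gamma_c^{9k}f\|ds+CR^{-5}\sup_{s\in I_c}\|\Gamma_c^{9k}u(s)\|.\tag{4.2.5}$$

Let $\tau$ be the ordinary length of a half $I_c^\pm$, so that $\tau\ge c/\Lambda$. The semi-norms of the local symbol of $U^*q^wU$ have integral $O(R)$ over $I_c^\pm$. By Lemma 2.2.3 they are at most $R^2/\tau$ there. Using $\partial_su=(q^w+iq_0^w)u+f$, we get, up to a negligible term,
$$\sup_{I_c^\pm}\|\Gamma_c^{9k}u\|\le\int\|\Gamma_c^{9k}f\|ds+\frac{CR^2}\tau\int_{I_c^\pm}\|\Gamma_c^{20k}u\|ds.\tag{4.2.6}$$

Finally, let $s\in I_c$ with $|s|\le T$, and let $|Y'-Y|\le A\ell$. The interval $I(s,Y',8\ell)$ contains $I(t,Y,3\ell)$ and has $|\cdot|_Y\le20\ell$. By (4.2.1), (4.2.4) and Lemma 4.1.1(b), there is $C_3=C_3(k)$ such that
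$$\Gamma_c^{20k}E_{8\ell}^{R/C_3}(s)\equiv0.\tag{4.2.7}$$

### 4.3. The region where some bracket is large

**Proposition 4.3.1.** *For $\psi\prec\tilde\psi$ and every scale $\ell\ge\ell_0(R)$,*
$$\sup_{|t|\le T}\|(1-E_\ell^R(t))\psi^wu(t)\|\le R^{k+2}\|\tilde\psi^wf\|_{L^2(\mathbb R^{1+n})}+\text{negligible}.$$

*Proof.* Let $\mathcal A(R,\bar\ell,\psi)$ be the maximum of the left side over $\ell_0(R)\le\ell\le\bar\ell$. Put $w=\psi^wu(t)$ and $E_\ell=E_\ell^R(t)$. Since $\|1-E_{2\ell}\|\le1$,
$$\|(1-E_{2\ell})w\|\le\|(1-E_\ell)w\|+\|(1-E_{2\ell})E_\ell w\|.$$
By (4.2.2) and almost orthogonality, up to negligible terms,
$$\|(1-E_{2\ell})E_\ell w\|^2\le C\sum_Y\sum_{c\text{ critical}}\|\operatorname{Op}(\phi_c)U^*\Phi_Yw\|^2,\qquad\|(1-E_{\ell_0})w\|^2\le\sum_{Y\text{ base}}\|\Phi_Yw\|^2.$$
Only cells near $\operatorname{supp}\psi$ matter. Let $\psi\prec\psi_1$, and put $w_1(s)=(1-E_{8\ell}^{R/C_3}(s))\psi_1^wu(s)$. By (4.2.3) and (4.2.5)–(4.2.7), each term of these sums is bounded, up to a negligible square, by
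$$CR^{2k}\Big(\int\|\Gamma_c^{20k}\psi_1^wf\|ds\Big)^2+CR^{-6}\int_{-T}^T\|\Gamma_c^{20k}w_1(s)\|^2\frac{ds}{|s-t|+\Lambda^{-1}}.$$

At a fixed scale, the balls have bounded overlap, and so do the enlarged cells of each chart. Hence $\sum_{Y,c}\|\Gamma_c^{20k}v\|^2\le C\|v\|^2$. Use this with Minkowski's inequality, and sum over the $O(\log\Lambda)$ scales. For large $\Lambda$ we obtain
$$\mathcal A(R,\bar\ell,\psi)\le R^{k+1}\|\psi_1^wf\|+R^{-1}\mathcal A(R/C_3,8\bar\ell,\psi_1)+\text{negligible}.$$

The condition on $T$ is the same for all the values of $R$ and $\bar\ell$ that arise. Iterate $j$ times with cutoffs nested between $\psi$ and $\tilde\psi$. The last term is $O(R^{-j})\sup\|u(t)\|$, and $j$ is arbitrary. ∎

### 4.4. The multiplier where all brackets are small

From now on $\ell$ is a scale comparable to $\Lambda^{1/2}/K$. Take a partition of unity $(\theta_j)$ near $[-T,T]$, with $|\theta_j'|\le CK$. Let $\theta_j$ be supported within $c/K$ of a point $t_j\in[-T,T]$, where $c$ is so small that $|[t_j,t]|_Y\le\ell/2$ for $t\in\operatorname{supp}\theta_j$ and all $Y$. Put
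$$E_j=E_\ell^R(t_j),\qquad\mathcal E(t)=\sum\theta_j(t)E_j,\qquad E'(t)=E_{4\ell}^{R/(8C_1^2)}(t).$$

**Lemma 4.4.1.** *For $|t|\le T$, we have $(1-\mathcal E)E'\equiv0$, $[L,\mathcal E]E'\equiv0$ and $\|[L,\mathcal E]\|\le CR^2K$.*

*Proof.* Let $t\in\operatorname{supp}\theta_j$ and $I=I(t_j,Y,\ell)$. The intervals $I(t,Y',4\ell)$ with $Y'$ near $Y$ contain $I$. Apply Lemma 4.1.1 in the chart at $(t_j,Y,\ell)$. A cell with $S_I(X_c)\le R/2C_1$ is annihilated by $1-E_Y$, and every other cell is annihilated by $E'(t)$. If (2.3.1) fails, then $\Phi_YE'(t)\equiv0$.

Hence $(1-E_j)BE'(t)\equiv0$ for $B=1$, $q^w$, $q_0^w$. This gives the first two assertions, because $\sum\theta_j'=0$ and $[B,E_j]=(1-E_j)B-B(1-E_j)$.

On cells which are not outer, the semi-norms of the symbol of $U^*q^wU$ have integral $O(R)$ over $I$, by Lemma 2.3.2. Since $I$ has length at least $c/K$, Lemma 2.2.3 and almost orthogonality give $\|q(t)^wE_j\|\le CR^2K$. ∎

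Let $M$ be the multiplier of Theorem 1.4.1 for $q$.

**Lemma 4.4.2.** *For $|t|\le T$, $\|M(t)\psi^w\mathcal E(t)\|\le CR/\ell$.*

*Proof.* By almost orthogonality in $Y$, it suffices to bound $M(t)v$ for $v=\psi^w\Phi_Y^*E_Yg$, where $\|g\|=1$ and $E_Y$ is attached to $I=I(t_j,Y,\ell)$ with $t\in\operatorname{supp}\theta_j$. We may assume (2.3.1). In this proof $b=\frac12q_I$.

*Localization.* In the chart, $v$ is microlocally supported in the cells which are not outer. Hence $\|b^wv\|\le CR$ by Lemma 2.3.2(iii).

In the coordinates of $\kappa_0$, take the product of three cutoffs: one to $|x_1|\le C\ell$, one to $|\xi_1|\le R^{1/2}$, and one at scale $R^{1/2}$ to the $X'$-projection of these cells. This product is a symbol both in the calculus of the chart and in $S(1,R^{1/2})$, and it equals 1 on the cells. By Egorov's theorem and Lemma 2.3.2, $\Pi_Zv$ is therefore negligible in $L^2(dZ)$ outside
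$$\Omega=\{Z:\ |Z-Z_0|\le CR^{1/2}\text{ for some }Z_0\text{ with }|Z_0-Y|\le C\ell,\ S_I(Z_0)\le CR\}.$$

*The symbol on $\Omega$.* Take such $Z$ and $Z_0$, and let $e$ be given by Lemma 2.2.1 at $Z_0$. The function
$$\beta(s)=1+R^{-1}|q(s,Z_0)|+R^{-1/2}\big|\nabla q(s,Z_0)-|\nabla q(s,Z_0)|e\big|$$
has bounded integral over $I$. The integral of $|\nabla q(s,Z_0)|$ is at least $\ell/4$ on each side of $t$ in $I$. So there are $s_-<t<s_+$ with $|\nabla q(s_\pm,Z_0)|\ge c\ell\beta(s_\pm)$. For $X-Z_0=O(R^{1/2})$, Taylor's formula gives
$$q(s_\pm,X)/|\nabla q(s_\pm,Z_0)|=e\cdot(X-Z_0)+O(R/\ell).$$

By Theorem 1.4.1(a), $\delta(s_\pm,Z)=e\cdot(Z-Z_0)+O(R/\ell)$. By monotonicity the same holds for $\delta(t,Z)$. By (c), $\Theta(t,Z)=O(R/\ell)$. Taylor's formula also gives $b(Z)/|\nabla b(Z)|=e\cdot(Z-Z_0)+O(R/\ell)$. Therefore
$$\mu(t,\cdot)=a_1b+O(R/\ell)\ \text{ on }\Omega,\qquad a_1=\chi_{C\ell}(\cdot-Y)\,\gamma(t,\cdot)/|\nabla b|.$$
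By (b), $|a_1|\le C/\ell$ and $|\nabla a_1|\le C/\ell^2$.

*Quantization.* We have
$$a_1^{\rm Wick}b^w-(a_1b)^{\rm Wick}=(2\pi)^{-n}\int a_1(Z)\,\Pi_Z\,(b-b(Z))^w\,dZ.$$
Expand $b$ to first order at $Z$. Since $b''$ is bounded with all its derivatives, the remainder contributes an operator with symbol in $S(1/\ell,1)$. Each $\Pi_Z(X_i-Z_i)^w$ is a constant linear combination of $Z$-derivatives of $\Pi_Z$. Integrating by parts, the linear term is $O(\sup|\nabla(a_1\nabla b)|)=O(1/\ell)$. Thus
$$\|Mv\|\le C\ell^{-1}\|b^wv\|+CR/\ell\le CR/\ell.\qquad∎$$

*End of the proof of Theorem 2.1.1.* Norms are now those of $L^2(\mathbb R^{1+n})$. Take $\psi\prec\psi_1\prec\tilde\psi$, and put $u_0=\mathcal E\psi_1^wu$ and $v=\psi^wu_0$. The operator $\mathcal E$ moves microlocal supports by only $O(\ell)$, so $\psi^w\mathcal E[L,\psi_1^w]\equiv0$. By Lemma 4.4.1 and Proposition 4.3.1 applied to $E'$, up to negligible terms,
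$$\|\psi^wu-v\|\le CR^{k+2}\|\tilde\psi^wf\|,\qquad\|\psi^wLu_0\|\le CR^{k+4}K\|\tilde\psi^wf\|.\tag{4.4.1}$$

With $q_1=\{q,\psi\}$, a real symbol in $S(1,\Lambda^{1/2})$, we have
$$(\partial_t-q^w)v=\psi^wLu_0+iq_0^wv+iq_1^wu_0+O(\Lambda^{-1})u_0.$$
Take the real part of the scalar product with $Mv$. By (1.4.2), the operators $[M,q_0^w]$ and $\psi^wMq_1^w-q_1^wM\psi^w$ are $O(\Lambda^{-1/2})$. So the last three terms contribute at most $C\Lambda^{-1/2}\|u\|^2$, with $C$ independent of $T$.

By (1.4.1) and Lemma 4.4.2,
$$T^{-1}\|v\|^2\le C'RK\|\psi^wLu_0\|\,\|u\|+C\|u\|^2.$$
Hence $\|v\|\le C''RK\|\psi^wLu_0\|+CT^{1/2}\|u\|$, where only $C'$ and $C''$ may depend on $T$. Combine this with (4.4.1) and note that $R^{k+5}K^2=O(\Lambda^{3\varepsilon/4})$. ∎

## 5. From semi-classical to local estimates

### 5.1. Summation over frequencies

Let $q(t,x,\xi)$ be real, homogeneous of degree 1 for large $\xi$, and satisfy (1.3.1). Let $r$ be a complex symbol of order 0. Both are smooth in $t$ and compactly supported in $x$. Put $L=\partial_t-q^w-r^w$, and let $\|\cdot\|_{(\sigma)}$ be the norm of $L^2(\mathbb R_t;H^\sigma(\mathbb R^n))$.

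**Proposition 5.1.1.** *Let $\psi\prec\tilde\psi$ be conic cutoffs in $(x,\xi)$, compactly supported in $x$. Let $\sigma\in\mathbb R$ and $0<\varepsilon<1/2$. For small $T$ and $u\in C_0^\infty((-T,T);\mathcal S)$,*
$$\|\psi^wu\|_{(\sigma-\varepsilon)}\le C_T\big(\|\tilde\psi^wLu\|_{(\sigma)}+\|u\|_{(\sigma-1)}\big)+CT^{1/2}\|u\|_{(\sigma-\varepsilon)},$$
*with $C$ independent of $T$.*

*Proof.* Put $\phi=\int_0^t\operatorname{Re}r$. Modulo an operator of order $-1$,
$$(e^{-\phi})^wL=(\partial_t-q^w-iq_0^w)(e^{-\phi})^w,\qquad q_0=\operatorname{Im}r+\{\phi,q\}.$$
Since $(e^{-\phi})^w$ is elliptic, we may assume $r=iq_0$.

On $|\xi|\sim\Lambda=2^j$, multiply the symbols by a dyadic cutoff and make the symplectic dilation which gives $x$ and $\xi$ the same scale $\Lambda^{1/2}$. We are then in the setting of Theorem 2.1.1. Take three nested cutoffs $\psi_j\prec\psi_j'\prec\psi_j''$ in this annulus, with $\psi_j$ a dyadic piece of $\psi$ and $\psi''_j\prec\tilde\psi$. Apply the theorem to $(\psi_j'')^wu$, with the pair $\psi_j\prec\psi_j'$. The operator $(\psi_j')^w[L,(\psi''_j)^w]$ is smoothing, uniformly in $j$.

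Multiply by $2^{j(\sigma-\varepsilon)}$, square and sum. The low frequencies are bounded by $C_T\|u\|_{(\sigma-1)}$. ∎

### 5.2. Proof of Theorem 1.2.2

We may assume $\varepsilon<1/2$. We may also assume $\dim\mathcal M=n+1\ge2$, since in dimension one (1.2.1) forces ellipticity.

Let $\gamma_0$ be a characteristic point over $y_0$. We use the usual normal form, obtained from Malgrange's preparation theorem and Egorov's theorem [L3, §4.4]. It provides:

- coordinates $(t,x)$ centered at $y_0$;
- a homogeneous canonical transformation preserving $t$, which takes $\gamma_0$ to a point $\gamma_1=(0,0;0,\xi_0)$;
- associated properly supported Fourier integral operators $A,B$ of order 0, microlocally inverse to each other;
- an operator $E$ of order $1-m$, elliptic at $\gamma_0$.

These are such that $AEP^*B$ agrees microlocally, in a conic neighborhood of $\gamma_1$, with an operator $L$ as in §5.1.

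Let $\chi_0(\tau,\xi)$ be a conic cutoff equal to 1 near $\tau=0$ and supported in $|\tau|\le c|\xi|$. Take $\psi\prec\tilde\psi$ with $\psi=1$ near $(0,\xi_0)$. Choose the supports so small that, for small $t$, the support of $\tilde\psi\chi_0$ lies in that conic neighborhood. Tangential operators composed with $\chi_0(D)$ are ordinary pseudodifferential operators [H2, Theorem 18.1.35].

Let $v\in C_0^\infty$ be supported within $cT$ of $y_0$. Apply Proposition 5.1.1 to $u=\theta(t)\chi_0(D)Av$, where the cutoff $\theta\in C_0^\infty(-T,T)$ equals 1 on $[-T/2,T/2]$. Removing $\theta$ changes $u$ by a smoothing operator applied to $v$. The commutator $[L,\chi_0(D)]$ is microlocally supported in $\tau\ne0$, where $L$ is elliptic.

With $\Phi=B\psi^w\chi_0(D)A$, which is elliptic at $\gamma_0$ and independent of $T$, we obtain in ordinary Sobolev norms
$$\|\Phi v\|_{\sigma-\varepsilon}\le C_T\big(\|P^*v\|_{\sigma+1-m}+\|v\|_{\sigma-1}\big)+CT^{1/2}\|v\|_{\sigma-\varepsilon}.$$
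The same estimate holds at elliptic points. Cover the cosphere at $y_0$ by finitely many such neighborhoods and fix $T$ small. For $v$ supported near $y_0$ this gives
$$\|v\|_{\sigma-\varepsilon}\le C\big(\|P^*v\|_{\sigma+1-m}+\|v\|_{\sigma-1}\big).$$

The last term can be dropped on a smaller neighborhood $V$. Otherwise, Rellich's theorem would give a distribution $v\ne0$ supported at $y_0$ with $P^*v=0$. The leading part of the polynomial $\hat v$, multiplied by $\overline{p(y_0,\cdot)}$, would vanish. Then $p(y_0,\cdot)$ would vanish identically, contrary to (1.2.1).

Taking $\sigma=\varepsilon-s$, we get
$$\|v\|_{-s}\le C\|P^*v\|_{1+\varepsilon-s-m},\qquad v\in C_0^\infty(V).$$
The Hahn–Banach theorem gives Theorem 1.2.2. ∎

## A. Appendix: proof of Theorem 1.2.3

For $\sigma\ge0$ put
$$g_\sigma(y)=(y-1+i\sigma)^{-1/3}(y+1+i\sigma)^{-1/3},$$
with arguments in $[0,\pi]$. In $L^2(\mathbb R)$, $\|g_\sigma-g_0\|=O(\sigma^{1/6})$ as $\sigma\to0$, and $\|g_\sigma\|=O(\sigma^{-1/6})$ as $\sigma\to\infty$.

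We have $\bar g_0=e^{i\phi_0}g_0$, where $\phi_0$ is the *increasing* step function with values $4\pi/3$, $8\pi/3$, $4\pi$ and jumps at $\pm1$. Let $\phi_\delta$ be an increasing regularization of $\phi_0$ at scale $\delta$. Then
$$\|e^{-i\phi_\delta}\bar g_\delta-g_\delta\|=O(\delta^{1/6}).\tag{A.1}$$

For $j\ge8$, divide $I_j=[2^{-j},2^{1-j}]$ into three equal parts. Choose a smooth $a(t)\ge0$, supported in the closure of the union of the outer parts. It is to have positive integral on each outer part and to vanish near their end points. Let $\beta_j(t)$ increase from 0 to 1 inside the middle part of $I_j$. With $\Lambda_j$ to be chosen and $\delta_j=\Lambda_j^{-1/j}$, put
$$V(t,x_1)=\sum_j\beta_j(t)\,\Lambda_j^{-1}\delta_j^{-1}\phi'_{\delta_j}(x_1/\delta_j).$$
The $C^l$ norm of the $j$-th term is at most $C_{j,l}\Lambda_j^{-1+(2l+2)/j}$. So $V$ is smooth if $\Lambda_j$ grows fast enough, and it is nondecreasing in $t$.

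Let $\chi_0(\tau,\xi_1,\xi_2)$ be a conic cutoff supported in $\xi_2>0$ and equal to 1 near $(0,0,1)$. Define $P$, properly supported, by
$$P^*=D_t+ia(t)(D_1+VD_2)\chi_0(D)$$
modulo a smoothing operator. It satisfies (1.2.1) and (ψ).

Fix $j$ and write $\delta=\delta_j$ and $\Lambda=\Lambda_j$. Let $s(t)$ be the primitive of $a$ which vanishes on the middle part of $I_j$. With $\sigma=\delta+|s(t)|/\delta$, put
$$U(t,x_1)=\delta^{-1/2}\big[(1-\beta_j)g_\sigma+\beta_je^{-i\phi_\delta}\bar g_\sigma\big](x_1/\delta).$$
On the outer parts of $I_j$, $U$ solves
$$\partial_tU=a\big(D_1+\beta_j\delta^{-1}\phi_\delta'(x_1/\delta)\big)U.$$
On the middle part, $\|U\|\ge c$, and $\|\partial_tU\|\le C_j\delta^{1/6}$ by (A.1). Near the ends of $I_j$, and in $|x_1|\ge2^{-j-1}$, the norm of $U$ is at most $C_j\delta^{1/6}$.

Let $v_j=e^{i\Lambda x_2}\theta_j(t,x)U$. Here $\theta_j$ is a product cutoff supported in $I_j\times\{|x|\le2^{-j}\}$, whose $t$-derivative is supported near the ends of $I_j$. Each derivative of $\theta_jU$ costs at most $C_j\delta^{-2}\le C_j\Lambda^{1/4}$, so $\chi_0(D)v_j-v_j=O(\Lambda^{-\infty})$.

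On $I_j$, the terms of $V$ with smaller index vanish. Those with larger index are $O(\Lambda^{-2})$ if the sequence grows fast enough. Thus, with constants independent of $\Lambda$,
$$\|v_j\|\ge c_j,\qquad\|P^*v_j\|\le C_j\Lambda^{-1/(6j)},\qquad\|P^*v_j\|_{H^1}\le C_j\Lambda^2.$$
Splitting frequencies at $\Lambda^6$ and using $\omega(\lambda)=O(\lambda^{1/2})$,
$$\|\omega(|D|)P^*v_j\|\le C_j\big(\omega(\Lambda^6)\Lambda^{-1/(6j)}+\Lambda^{-1}\big).$$
Choose the $\Lambda_j$ successively so large that this is at most $c_j/j$.

Suppose $Pu=f$ were solvable in a fixed neighborhood of 0, with $u\in\omega(|D|)L^2$, for every $f\in L^2$. The uniform boundedness principle would give $\|v\|\le C\|\omega(|D|)P^*v\|$ for test functions supported in that neighborhood. The functions $v_j$ contradict this. ∎
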